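\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Main}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{problem}[definition]{Problem}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\Leb{{\rm Leb}}
\def\dist{{\rm dist}}
\def\cD{\mathcal{D}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}

\title[Mixing flows equidistributed along primes and polynomials]
{Analytic mixing flows whose orbits all equidistribute along primes and polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for almost every smooth time change of the horocycle flow of a closed hyperbolic surface, every orbit equidistributes along the primes and along every nonconstant polynomial. This gives real analytic, conservative, mixing diffeomorphisms with these properties.
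\end{abstract}

\maketitle

\section{Introduction}

Let $(\phi_t)$ be a continuous flow on a compact manifold $M$ preserving a probability measure $\nu$. We write $\nu(F)=\int F\,d\nu$. This paper is about orbits that are observed only at a sparse set of times.

\begin{definition}\label{def:equi}
The flow $(\phi_t)$ is {\em equidistributed along} a real sequence $(a_n)$ if for every $F\in C(M)$
$$
\lim_{N\to\infty}\ \sup_{x\in M}\Big|\frac1N\sum_{n\le N}F(\phi_{a_n}x)-\nu(F)\Big|=0 .
$$
The same definition applies to a diffeomorphism and a sequence of integers. When $a_n$ is the $n$-th prime $p_n$, one says that the system satisfies a {\em prime number theorem}.
\end{definition}

Averages along integer polynomials and along primes converge at {\em almost every} point, by the theorems of Bourgain and Wierdl \cite{Bou,Wie}. Convergence at {\em every} point is much more delicate, and unique ergodicity of all powers does not guarantee it \cite{Pav}. It holds for nilsystems \cite{Lei,GT}. A prime number theorem is also known for uniquely ergodic analytic skew products of the torus \cite{KLR} and for some weakly mixing smooth flows \cite{Kan}. For certain mixing Kochergin flows, \cite{Kan} obtains it along a subsequence of values of $N$.

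The main test case among mixing systems is the horocycle flow. Conjectures going back to Shah and Margulis \cite{Sha,Mar} predict that on a compact quotient all of its orbits equidistribute along polynomials, along the powers $n^c$, and along the primes. Venkatesh \cite{Ven} proved this for $n^c$ with $c$ slightly larger than $1$, and after \cite{TV} the range was extended to $c<1+\frac1{13}$ in \cite{FFT}. Partial results for primes and almost primes are in \cite{SU,McA,FKR}. M\"obius orthogonality along the linear sequence $a_n=n$ is proved in \cite{BSZ}, and for time changes in \cite{KLU,FF2}.

To the best of our knowledge, it has remained open whether {\em any} smooth conservative mixing system is equidistributed along the primes, or along the squares. We answer both questions.

\begin{Main}\label{thm:A}
There is a real analytic diffeomorphism of a closed three dimensional manifold which preserves a real analytic volume, is mixing, and is equidistributed along $(P(n))$ and along $(P(p_n))$ for every nonconstant $P\in\mathbb Z[t]$. In particular, it satisfies a prime number theorem.
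\end{Main}

Our examples are time one maps of time changes, a notion we now recall.

\begin{definition}\label{def:tc}
Let $(h_s)$ be a smooth flow on $M$ preserving a probability measure $\mu$. For $f\in C(M)$ put
$$I_f(x,u)=\int_0^u f(h_sx)\,ds .$$
For a positive $\tau\in C^1(M)$, the {\em time change} $(h^\tau_t)$ is defined by
$$h^\tau_t x=h_u x,\qquad\text{where}\quad I_\tau(x,u)=t .$$
It preserves the probability measure $\mu_\tau=\tau\mu/\mu(\tau)$.
\end{definition}

Let $S$ be a closed connected oriented hyperbolic surface. Let $M=\Gamma\backslash PSL(2,\R)$ be its unit tangent bundle, $\pi:M\to S$ the projection, and $\mu$ the normalized Liouville measure. The horocycle and geodesic flows are
$$
h_sx=x\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
g_rx=x\begin{pmatrix}e^{-r/2}&0\\0&e^{r/2}\end{pmatrix},
\qquad\text{so that}\quad g_rh_s=h_{e^rs}g_r .
$$
We denote by $X$ the generator of $(g_r)$, and we identify a function on $S$ with its lift to $M$. Let $(\varphi_k)_{k\ge0}$ be a real orthonormal basis of $L^2(S)$ with $-\Delta\varphi_k=\lambda_k\varphi_k$ and $0=\lambda_0<\lambda_1\le\dots$. Set
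\begin{equation}\label{eq:ei}
e_{2k-1}=\varphi_k,\qquad e_{2k}=X\varphi_k\qquad(k\ge1).
\end{equation}
These functions have zero mean. They are linearly independent, because the $\varphi_k$ are even in the velocity, the $X\varphi_k$ are odd, and the differentials $d\varphi_k$, $k\ge1$, are independent.

By a {\em random perturbation} we mean a series $\Xi=\sum_{i}\zeta_ie_i$ which converges almost surely in $C^1(M)$, where the $\zeta_i$ are independent real random variables, each having a density. The coefficients may decay as fast as one likes. Theorem \ref{thm:A} is a consequence of the following statement, in which ${\rm Mob}$ is the M\"obius function.

\begin{Main}\label{thm:B}
Let $\bar\tau\in C^1(M)$, let $\Xi$ be a random perturbation, and let $\tau=\bar\tau+\Xi$. Almost surely on the event $\{\tau>0\}$, the following holds simultaneously for all the sequences
$$
a_n=P(n),\quad a_n=P(p_n),\quad a_n=n^c,\quad a_n=p_n^c
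\qquad(P\in\R[t]\text{ nonconstant},\ c>0).
$$
\begin{enumerate}
\item[(a)] The flow $(h^\tau_t,\mu_\tau)$ is equidistributed along $(a_n)$.
\item[(b)] For every $F\in C(M)$, $\frac1N\sum_{n\le N}{\rm Mob}(n)F(h^\tau_{a_n}x)\to0$ uniformly in $x$.
\end{enumerate}
Moreover, given any sequence $(a_n)$ of distinct integers of at most polynomial growth, (a) and (b) hold for it almost surely on $\{\tau>0\}$.
\end{Main}

Take each $\zeta_i$ uniformly distributed on a sufficiently short interval around $0$, so that the law of $\Xi$ is compactly supported in $C^\infty(M)$. Since $\bar\tau$ is arbitrary, the exceptional time changes form a shy subset of $C^\infty(M)$ in the sense of \cite{HSY}. Thus the analogue of the Shah--Margulis conjectures is true for a prevalent smooth time change.

We stress that the theorem does not decide the case of a given $\tau$, and in particular it does not prove the conjectures for $\tau\equiv1$. Also, in the last assertion the exceptional set has to depend on the sequence: the integer times at which a typical orbit visits a small ball form a sequence of linear growth along which equidistribution fails.

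The idea of the proof comes from the work of Dolgopyat, Fayad and Kanigowski \cite{DFK} on the central limit theorem in zero entropy. They use the ergodic integrals of zero mean functions over a parabolic flow, which are sublinear but polynomially large, as the clock of a second flow. A single function gives a weak bound on the set where the clock stalls. They therefore take many functions, depending on independent generic parameters (the positions of the saddles of a Kochergin flow). The weak bounds then multiply to give a high negative power of the time, and the Borel--Cantelli lemma selects good parameters.

We let such a clock run the parabolic flow itself, which is what a time change does. With a large but fixed number of parameters, the probability that a given orbit is badly distributed along $a_1,\dots,a_N$ becomes smaller than a prescribed power of $N$. A parabolic flow has only polynomially many distinguishable orbits, so almost surely none of them is bad. Laplace eigenfunctions take the place of the saddles. The main new step is to show that, {\em along every orbit and at every scale}, a fixed finite set of them can approximate a prescribed clock.

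In Section \ref{sec:crit} we isolate this property and state a criterion for sparse equidistribution. The criterion is proved in Sections \ref{sec:choice} and \ref{sec:tech}. In Section \ref{sec:horo} we verify its hypotheses for horocycle flows, and Section \ref{sec:an} deals with the analytic case.

\section{Sparse equidistribution for time changes of steerable flows}\label{sec:crit}

In this section and the next two, $(h_s)$ is a smooth flow on an arbitrary closed connected Riemannian manifold $M$, preserving a probability measure $\mu$. We put $\|f\|=\sup|f|+{\rm Lip}(f)$. We fix a linearly independent sequence $(e_i)$ of zero mean $C^1$ functions and let $E_i={\rm span}(e_1,\dots,e_i)$. Random perturbations are defined as before. For a function $\psi$ on $\R$ we write $\|\psi\|_{C^6}=\max_{k\le6}\sup|\psi^{(k)}|$.

\begin{definition}\label{def:steer}
The flow $(h_s)$ is {\em steerable} by $(e_i)$ if the following conditions hold.
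\begin{enumerate}
\item[$P1$.] It is uniquely ergodic.
\item[$P2$.] There are $C,D>0$ with $\dist(h_sx,h_sx')\le C(1+|s|)^D\dist(x,x')$ for all $s,x,x'$.
\item[$P3$.] There is $C_0\ge1$ such that for every $\eta>0$ one can find a space $E=E_i$ and a constant $C_\eta$ with the following property. Let $x\in M$, $T\ge1$, and $\psi\in C_c^\infty((-2,2))$ with $\psi(0)=0$ and $\|\psi\|_{C^6}\le1$. Then there is $f\in E$ with $\|f\|\le C_\eta T^{-1/2}$ such that
$$
|I_f(x,u)-\psi(u/T)|\le\eta\quad\text{and}\quad |I_f(x,u)|\le C_0(|u|/T)^{1/2}
\qquad\text{for all }|u|\le T .
$$
\end{enumerate}
\end{definition}

It is essential that $E$ does not depend on $x$ and $T$, and that $C_0$ does not depend on $\eta$.

\begin{definition}\label{def:adm}
Let $0<\delta<1$. A real tuple $(a_1,\dots,a_N)$ is {\em $\delta$-admissible} if $|a_n|\le N^{1/\delta}$ for all $n$, and every interval of length one contains $a_n$ for at most $N^{1-\delta}$ indices $n$.

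A family of sequences $(a_n(\theta))_{n\ge1}$, indexed by a compact set $\Theta\subset\R^d$, is {\em admissible} if for some $\delta$ and all large $N$ the tuples $(a_n(\theta))_{n\le N}$ are $\delta$-admissible for all $\theta$, and the functions $a_1,\dots,a_N$ are $N^{1/\delta}$-Lipschitz on $\Theta$.
\end{definition}

\begin{proposition}\label{prop:crit}
Let $(h_s)$ be steerable by $(e_i)$. Fix an admissible family $(a_n(\theta))$, weights $\alpha_n\in[-1,1]$, a function $\bar\tau\in C^1(M)$ and a random perturbation $\Xi$. Put $\tau=\bar\tau+\Xi$. Almost surely on $\{\tau>0\}$, for every $F\in C(M)$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\ \sup_{\theta\in\Theta,\ x\in M}
\Big|\frac1N\sum_{n\le N}\alpha_n\big(F(h^\tau_{a_n(\theta)}x)-\mu_\tau(F)\big)\Big|=0 .
\end{equation}
\end{proposition}

\begin{Main}\label{thm:C}
The horocycle flow of a closed hyperbolic surface is steerable by the functions \eqref{eq:ei}.
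\end{Main}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $m_n$ stand for $n$ or $p_n$. These are distinct positive integers, and $m_N=O(N\ln N)$ by Chebyshev's bound. Fix an integer $H\ge2$.

Consider the polynomials $P$ of a given degree $d\ge1$ whose coefficients have modulus at most $H$ and whose leading coefficient has modulus at least $1/H$. Outside a fixed bounded interval they satisfy $|P'|\ge1/(2H)$. So the number of integers that $P$ sends into an interval of length one is bounded in terms of $d$ and $H$. Next, for $c\in[1/H,H]$ an interval of length one contains $O(m_N^{1-1/H})$ of the numbers $m_n^c$, $n\le N$. In both cases the sizes of the terms, and their Lipschitz constants in the parameter, are polynomial in $N$. Hence these families are admissible, and countably many of them contain all the sequences listed in the theorem. A single sequence of distinct integers of polynomial growth is admissible as well.

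By Theorem \ref{thm:C} we may apply Proposition \ref{prop:crit} to each of these families. The weights $\alpha_n=1$ give (a). The weights $\alpha_n={\rm Mob}(n)$ give (b), since $\sum_{n\le N}{\rm Mob}(n)=o(N)$.
\end{proof}

Our argument uses more and more parameters as the required precision increases. This suggests the following question.

\begin{problem}
Is there a finite dimensional space $E\subset C^\infty(M)$ such that for Lebesgue almost every small $f\in E$ the time change of the horocycle flow by $1+f$ satisfies a prime number theorem?
\end{problem}

\section{Construction of the good time changes}\label{sec:choice}

\subsection{Overview of the construction}

By $P3$, a tiny change of $\tau$ can delay the orbit of $x$ by independently chosen amounts at $B$ well separated times in a window of length $T$. It hardly affects times that are much closer to $0$. We can therefore do this at about $\ln N$ scales at once, always within the same finite dimensional space. Each delay is long enough for unique ergodicity to average the observable. A martingale inequality then bounds the probability of a bad average by $N^{-cB/\ln B}$, and we take $B$ large.

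In \S\ref{ss:prel} we collect elementary facts on time changes. In \S\ref{ss:combs} we describe the configurations of times to which the argument applies, and in \S\ref{ss:pert} we state the estimate for one configuration. These two steps are proved in Section \ref{sec:tech}. In \S\ref{ss:end} we deduce Proposition \ref{prop:crit}.

Until the last step of \S\ref{ss:end} we fix a $C^1$ function $F$ with $\|F\|\le1$, a number $\eps\in(0,1)$ and a number $Q\ge1$. Let
$$\Omega_Q=\{\tau\in C^1(M):\ \tau\ge1/Q,\ \|\tau\|\le Q\}.$$
Given finitely many times $(a_n)_{n\in\mathcal I}$ and weights $\alpha_n\in[-1,1]$, we write
$$
\cD(\tau,x)=\frac1{\#\mathcal I}\sum_{n\in\mathcal I}\alpha_n\big(F(h^\tau_{a_n}x)-\mu_\tau(F)\big),
\qquad \cD(\tau)=\sup_{x\in M}|\cD(\tau,x)| .
$$
Note that $\cD(\tau)$ is unchanged if the same number is added to all the times. We fix a Lebesgue measure $\Leb_E$ on each of the spaces $E=E_i$.

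\subsection{Preliminary estimates on time changes}\label{ss:prel}

\begin{lemma}\label{lem:tc}
\begin{enumerate}
\item[(i)] Uniformly in $\tau\in\Omega_Q$ and $x\in M$,
$$
\lim_{|u|\to\infty}\frac{I_\tau(x,u)}u=\mu(\tau),\qquad
\lim_{L\to\infty}\frac1L\int_0^LF(h^\tau_sx)\,ds=\mu_\tau(F).
$$
\item[(ii)] There is $\Lambda_Q$ such that for all $\tau\in\Omega_Q$
$$
\dist(h^\tau_tx,h^\tau_{t'}x')\le \Lambda_Q\big(|t-t'|+(1+|t|)^{D+1}\dist(x,x')\big).
$$
\item[(iii)] If $\tau,\tau'>0$ and $I_{\tau'}(x,u)=t$, then $h^{\tau'}_tx=h^\tau_{t-I_{\tau'-\tau}(x,u)}x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By $P1$, ergodic averages converge uniformly in $x$, and uniformly over precompact subsets of $C(M)$. The functions $\tau$ and $F\tau$, $\tau\in\Omega_Q$, form such a subset. If $L=I_\tau(x,u)$, then $u\ge L/Q$ and $\int_0^LF(h^\tau_sx)\,ds=I_{F\tau}(x,u)$. This gives (i).

Let $I_\tau(x,u)=t$ and $I_\tau(x',u')=t'$. Then $|u|\le Q|t|$, and $P2$ gives
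$$
|u-u'|\le Q|I_\tau(x',u)-t'|\le Q|t-t'|+CQ^2(1+|u|)^{D+1}\dist(x,x').
$$
A second application of $P2$ gives (ii). In (iii), both sides are equal to $h_ux$.
\end{proof}

\subsection{Choosing the times}\label{ss:combs}

\begin{definition}\label{def:comb}
Let $\rho\ge2$, $B\ge1$ and $J\ge1$ be integers. A {\em $(\rho,B,J)$-comb} is a set of $JB$ distinct real numbers $t_{j,b}$, $1\le j\le J$, $1\le b\le B$, for which there are a {\em center} $t_0\in\R$ and {\em scales} $1\le T_1<\dots<T_J$ such that
\begin{itemize}
\item $T_{j+1}\ge\rho^{32}T_j$ for $j<J$;
\item for each $j$, the mutual distances between the $B+1$ numbers $t_0,t_{j,1},\dots,t_{j,B}$ lie in $[T_j/\rho,T_j]$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:comb}
Let $0<\sigma<1$ and $n\ge1$, and suppose that $2B+3\le\rho^{\sigma/4}$. Let $A\subset[0,\rho^n)$ meet at least $\rho^{\sigma n}$ of the intervals $[k,k+1)$, $k\in\mathbb Z$. Then $A$ contains a $(\rho,B,J)$-comb with
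$$J\ge\sigma n/64,\qquad \rho^{\sigma n/4}\le T_1\le T_J\le\rho^n .$$
\end{proposition}

\subsection{Choosing the perturbation}\label{ss:pert}

Put $D'=(D+1)\dim M$.

\begin{proposition}\label{prop:one}
For every sufficiently large integer $\rho$ there are a space $E=E_i$ and constants $T_*,C_*$ with the following property. Take as times a $(\rho,B,J)$-comb with $B\le\rho$ and $T_1\ge T_*$, and take arbitrary weights in $[-1,1]$. Then for every $\bar\tau\in C^1(M)$
$$
\Leb_E\{f\in E:\ \bar\tau+f\in\Omega_Q,\ \cD(\bar\tau+f)>5\eps\}\le C_*T_J^{D'}e^{-\eps^2JB/8}.
$$
\end{proposition}

\subsection{Proof of Proposition \ref{prop:crit}}\label{ss:end}

The next lemma plays the role of the estimate on intersections of generic translates in \cite{DFK}.

\begin{lemma}\label{lem:power}
For every $\delta\in(0,1)$ and $\beta>0$ there are $E=E_i$ and $N_0$ with the following property. Take as times a $\delta$-admissible $N$-tuple with $N\ge N_0$, and take arbitrary weights in $[-1,1]$. Then for every $\bar\tau\in C^1(M)$
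$$
\Leb_E\{f\in E:\ \bar\tau+f\in\Omega_Q,\ \cD(\bar\tau+f)>6\eps\}\le N^{-\beta}.
$$
\end{lemma}

\begin{proof}
Let $\sigma=\delta^2/4$ and $B=\lfloor(\rho^{\sigma/4}-3)/2\rfloor$. Fix $\rho$ so large that Proposition \ref{prop:one} applies and
\begin{equation}\label{eq:rho}
\frac{\eps^2\sigma B}{512\ln\rho}\ge \beta+2+\frac{D'}\delta .
\end{equation}
Let $E$ be the corresponding space. Let $n$ be the least integer with $\rho^n>2N^{1/\delta}$. After a translation all the times lie in $[0,\rho^n)$.

By admissibility, the times attached to any set of at least $N^{1-\delta/2}$ indices meet at least $N^{\delta/2}$ intervals $[k,k+1)$. For large $N$ we have $N^{\delta/2}\ge\rho^{\sigma n}$, so these times contain a comb as in Proposition \ref{prop:comb}. We remove the $JB$ indices of this comb and repeat. In this way $\{1,\dots,N\}$ is split into at most $N$ combs and fewer than $N^{1-\delta/2}$ remaining indices. For large $N$, each of the combs satisfies
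$$
T_1\ge T_*,\qquad T_J\le2\rho N^{1/\delta},\qquad JB\ge\frac{\sigma B\ln N}{64\ln\rho}.
$$
By Proposition \ref{prop:one} and \eqref{eq:rho}, the union of the exceptional sets of all these combs has measure at most $C_*(2\rho)^{D'}N^{-\beta-1}$. If $f$ is outside this union and $\bar\tau+f\in\Omega_Q$, then the full tuple satisfies $\cD(\bar\tau+f)\le5\eps+2N^{-\delta/2}$. The lemma follows for $N$ large.
\end{proof}

Now let $(a_n(\theta))$ be an admissible family with exponent $\delta$, where $\Theta\subset\R^d$. Apply Lemma \ref{lem:power} with $\beta=2d/\delta+2$ to the points of an $N^{-2/\delta}$-net in $\Theta$, which can be taken to have $O(N^{2d/\delta})$ elements. For $\tau\in\Omega_Q$, passing from $\theta$ to the nearest point of the net changes $\cD(\tau)$ by at most $\Lambda_QN^{-1/\delta}$, by Lemma \ref{lem:tc}(ii).

Let $\cN=\cN(F,\eps,Q)$ be the Borel set of those $\tau\in\Omega_Q$ for which the upper limit of the supremum in \eqref{eq:main} exceeds $7\eps$. Since $\sum N^{-2}<\infty$, the Borel--Cantelli lemma gives
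\begin{equation}\label{eq:null}
\Leb_E\{f\in E:\ \tau'+f\in\cN\}=0\qquad\text{for every }\tau'\in C^1(M).
\end{equation}
Write $E=E_{i_0}$ and condition on $(\zeta_i)_{i>i_0}$. The law of $\sum_{i\le i_0}\zeta_ie_i$ is absolutely continuous on $E$, so \eqref{eq:null} shows that $\bar\tau+\Xi\notin\cN$ almost surely.

Finally, let $1/\eps$ and $Q$ run through the integers $\ge2$. Let $F$ run through a countable set of $C^1$ functions with $\|F\|\le1$ which spans a dense subspace of $C(M)$. Every positive $C^1$ function lies in some $\Omega_Q$, and \eqref{eq:main} is preserved by linear combinations and uniform limits of $F$. This proves Proposition \ref{prop:crit}. \hfill$\Box$

\section{Proofs of the technical propositions}\label{sec:tech}

\subsection{Proof of Proposition \ref{prop:comb}}

We may assume that $A$ has at most one point in each interval $[k,k+1)$. Put $U_n=[0,\rho^n)$. Given $U_k$ with $k\ge1$, cut it into $\rho$ equal half open pieces. Let $U_{k-1}$ be a piece containing the largest number of points of $A$, and let $n_k$ be the number of pieces that meet $A$. Then $\#(A\cap U_k)\le n_k\,\#(A\cap U_{k-1})$, and $A\cap U_0$ is a single point $t_0$. Hence
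$$\rho^{\sigma n}\le\prod_{k=1}^nn_k .$$

Call $k$ {\em rich} if $k\ge\sigma n/4$ and $n_k\ge2B+3$. The other indices contribute at most $\rho^{\sigma n/4}(2B+3)^n\le\rho^{\sigma n/2}$ to the product. Since $n_k\le\rho$, there are at least $\sigma n/2$ rich indices. Keep the first of them and every $32$nd one after it. This gives $k_1<\dots<k_J$ with $J\ge\sigma n/64$, and we set $T_j=\rho^{k_j}$.

Among the pieces of $U_{k_j}$ that meet $A$, discard $U_{k_j-1}$ and its neighbors. At least $2B$ pieces remain, so we can select $B$ of them, no two of which are adjacent. Choose a point $t_{j,b}\in A$ in each. These points and $t_0$ lie in $U_{k_j}$ and are $T_j/\rho$-separated. Points with different $j$ are distinct, because $t_{j,b}\in U_{k_j}\setminus U_{k_j-1}$. \hfill$\Box$

\subsection{Proof of Proposition \ref{prop:one}}

By Lemma \ref{lem:tc}(i) there is $L\ge1$ such that
\begin{equation}\label{eq:L}
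\Big|\frac1L\int_0^LF(h^\tau_{t-s}x)\,ds-\mu_\tau(F)\Big|\le\eps
\qquad(\tau\in\Omega_{2Q},\ x\in M,\ t\in\R).
\end{equation}
Fix $\psi_*\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. We require
\begin{equation}\label{eq:rho0}
\rho\ge\max\big(8Q^2,\ C_0L,\ \|\psi_*\|_{C^6},\ 3\Lambda_{2Q}/\eps\big),
\end{equation}
and we let $E$ be the space given by $P3$ for $\eta=\rho^{-16}$. The constant $T_*$ will be increased twice below, independently of the comb, of $\bar\tau$ and of $x$.

After a translation we may assume that the center of the comb is $0$. All functions in $\bar\tau+E$ have the same mean $m$. We may assume that $1/Q\le m\le Q$, since otherwise the set to be estimated is empty.

By Lemma \ref{lem:tc}(ii), there is a set of $O(T_J^{D'})$ points of $M$ such that, for every $\tau\in\Omega_Q$, the maximum of $|\cD(\tau,\cdot)|$ over this set is at least $\cD(\tau)-\eps$. So it suffices to fix $x\in M$ and prove that
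\begin{equation}\label{eq:Z}
Z=\{\tau\in(\bar\tau+E)\cap\Omega_Q:\ |\cD(\tau,x)|>4\eps\}
\end{equation}
has measure at most $Ce^{-\eps^2JB/8}$, with $C$ depending only on $E$ and $Q$.

\medskip\noindent{\bf Step 1. The steering functions.}
Put $T_j'=2QT_j$ and $z_{j,b}=t_{j,b}/(mT_j')$. For each $j$, the points $0,z_{j,1},\dots,z_{j,B}$ lie in $[-\frac12,\frac12]$. Their mutual distances are at least $1/(2Q^2\rho)\ge4\rho^{-2}$. The functions
$$\psi_{j,b}(z)=\psi_*\big(\rho^2(z-z_{j,b})\big)$$
vanish at $0$ and satisfy $\|\psi_{j,b}\|_{C^6}\le\rho^{13}$. We apply $P3$ to $x$, $T_j'$ and $\rho^{-13}\psi_{j,b}$, and multiply the result by $\rho^{13}$. This gives $f_{j,b}\in E$ with $\|f_{j,b}\|\le C_\eta\rho^{13}T_j^{-1/2}$ such that, for $|u|\le T_j'$,
\begin{equation}\label{eq:fjb}
|I_{f_{j,b}}(x,u)-\psi_{j,b}(u/T_j')|\le\rho^{-3},\qquad
|I_{f_{j,b}}(x,u)|\le C_0\rho^{13}(|u|/T_j')^{1/2}.
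\end{equation}
The scales grow geometrically and $B\le\rho$, so for $T_*$ large
\begin{equation}\label{eq:small}
L\sum_{j,b}\|f_{j,b}\|\le\frac{\eps}{4Q}.
\end{equation}

Let $s=(s_{j,b})$ be independent random variables, uniformly distributed on $[0,L]$. For $\tau\in\bar\tau+E$ and $0\le j\le J$ define
$$\tau_j=\tau+\sum_{i\le j}\sum_{b}s_{i,b}f_{i,b}.$$
The functions $f_{j,b}$ do not depend on $\tau$. Hence, by translation invariance of Lebesgue measure and Fubini's theorem,
\begin{equation}\label{eq:fub}
\Leb(Z)=\int_{\bar\tau+E}\mathbb P(\tau_J\in Z)\,d\tau .
\end{equation}
Suppose that $\tau_J\in\Omega_Q$ for some value of $s$. Then \eqref{eq:small} shows that $\tau_j\in\Omega_{2Q}$ for all $j$ and all values of $s$. In particular the integrand in \eqref{eq:fub} vanishes outside a set of diameter at most $4Q$. It remains to fix such a $\tau$ and to show that
\begin{equation}\label{eq:goal}
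\mathbb P\big(|\cD(\tau_J,x)|>4\eps\big)\le2e^{-\eps^2JB/8}.
\end{equation}

\medskip\noindent{\bf Step 2. The delays.}
Fix $(j,b)$ and define $u$ by $I_{\tau_J}(x,u)=t_{j,b}$. Then $|u|\le T_j'$. Since $\mu(\tau_J)=m$ and $T_*/\rho\le|t_{j,b}|\le T_j$, Lemma \ref{lem:tc}(i) gives $|u/T_j'-z_{j,b}|\le\rho^{-2}$ when $T_*$ is large. Consequently $\psi_{j,b'}(u/T_j')$ equals $1$ for $b'=b$ and $0$ for $b'\neq b$.

We use the first inequality in \eqref{eq:fjb} at level $j$, and the second one at the levels $i>j$. Since $BL\le BLC_0\le\rho^2$, we obtain
$$
\big|I_{\tau_J-\tau_{j-1}}(x,u)-s_{j,b}\big|
\le BL\rho^{-3}+BLC_0\rho^{13}\sum_{i>j}\rho^{-16(i-j)}\le\frac3\rho .
$$
Put
$$Y_{j,b}=F\big(h^{\tau_{j-1}}_{t_{j,b}-s_{j,b}}x\big).$$
Parts (iii) and (ii) of Lemma \ref{lem:tc}, together with \eqref{eq:rho0}, give
\begin{equation}\label{eq:Y}
\big|F(h^{\tau_J}_{t_{j,b}}x)-Y_{j,b}\big|\le3\Lambda_{2Q}/\rho\le\eps .
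\end{equation}

\medskip\noindent{\bf Step 3. The martingale.}
Reveal the variables $s_{j,b}$ in lexicographic order. The variable $Y_{j,b}$ depends only on $s_{j,b}$ and on the $s_{i,b'}$ with $i<j$. Let $\bar Y_{j,b}$ be its conditional expectation given the variables preceding $s_{j,b}$. By \eqref{eq:L} we have $|\bar Y_{j,b}-\mu_{\tau_{j-1}}(F)|\le\eps$. By \eqref{eq:small},
$$|\mu_{\tau_{j-1}}(F)-\mu_{\tau_J}(F)|\le m^{-1}\|\tau_J-\tau_{j-1}\|\le\eps .$$
Combining these bounds with \eqref{eq:Y}, we see that $|\cD(\tau_J,x)|>4\eps$ implies
$$\Big|\sum_{j,b}\alpha_{j,b}\,(Y_{j,b}-\bar Y_{j,b})\Big|>\eps JB .$$
This is a sum of $JB$ martingale differences bounded by $2$. The Azuma--Hoeffding inequality \cite{Azu} states that a sum of $n$ martingale differences bounded by $c$ exceeds $t$ in modulus with probability at most $2e^{-t^2/(2nc^2)}$. This is \eqref{eq:goal}, and the proof is complete. \hfill$\Box$

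\section{Horocycle flows are steerable}\label{sec:horo}

We return to the setting of the introduction and prove Theorem \ref{thm:C}. Condition $P1$ is Furstenberg's theorem \cite{Fur}. Condition $P2$ holds with $D=2$, since the adjoint action of the unipotent subgroup is quadratic in $s$. It remains to prove $P3$.

The method of following horocycle integrals along the geodesic flow by a second order differential equation goes back to Ratner \cite{Rat} and Burger \cite{Bur}. The asymptotics of these integrals and their H\"older regularity were studied in \cite{FF1,BF}. We need a converse, which produces a function with prescribed integrals. We obtain it from the shifted wave equation, whose outgoing waves are familiar from Lax--Phillips theory \cite{LP}.

In this section $C$, and the constants in $O(\cdot)$, depend only on $S$ and on fixed cutoff functions. We use the Sobolev norms $\|v\|^2_{H^k}=\sum_i(1+\lambda_i)^k\langle v,\varphi_i\rangle^2$ on $S$.

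\subsection{Choosing the wave}

For $y\in M$ let
$$\Psi_y(\xi,r)=\pi(g_rh_\xi y).$$
This is the upper half plane point $\xi+ie^{-r}$, moved by an isometry and projected to $S$. So $\Psi_y$ is a locally isometric covering of $S$ by $\R^2$ with the metric $dr^2+e^{2r}d\xi^2$. In these coordinates
\begin{equation}\label{eq:lap}
\Delta=\partial_r^2+\partial_r+e^{-2r}\partial_\xi^2,\qquad
(Xv)(g_rh_\xi y)=\partial_r(v\circ\Psi_y)(\xi,r)
\end{equation}
for functions $v$ on $S$. Fix $\ell\in(0,1]$ such that every $\Psi_y$ is injective on $[-2\ell,2\ell]\times[-\ell,\ell]$. Fix also $\chi\in C_c^\infty((-\ell,\ell))$ with $\chi(0)=1$.

Let $x,T,\psi$ be as in $P3$, and let $K\ge2$ be a parameter to be chosen in terms of $\eta$. Set
$$R=\ln(T/\ell)\ge0,\qquad y=g_{-R}x,\qquad q(\xi)=\ell^{-1}\psi'(\xi/\ell).$$

\begin{lemma}\label{lem:wave}
There is a solution $w_t=\sum_{1\le\lambda_k\le K^4}c_k(t)\varphi_k$ of the equation $\ddot w=(\Delta+\frac14)w$, with $|c_k(t)|+|\dot c_k(t)|\le C$, such that the functions
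$$\Phi_t=\dot w_t-Xw_t-\tfrac12w_t$$
on $M$ satisfy
\begin{equation}\label{eq:init}
|\Phi_0(h_\xi y)-q(\xi)|\le C/K\qquad\text{for }|\xi|\le2\ell,
\end{equation}
and, for all $t\in\R$ and $y'\in M$,
\begin{equation}\label{eq:arc}
\int_0^1\Phi_t(h_sy')^2\,ds\le C,\qquad \int_0^1w_t(h_sy')^2\,ds\le CK^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Define $b\in C^\infty(S)$ by $b(\Psi_y(\xi,r))=q(\xi)\chi(Kr)$ for $(\xi,r)\in[-2\ell,2\ell]\times[-\ell,\ell]$, and by $b=0$ elsewhere. Its support has area $O(1/K)$, and its derivatives of order $k\le5$ are $O(K^k)$. Therefore
\begin{equation}\label{eq:b}
\|b\|_{H^k}\le CK^{k-1/2}\quad(0\le k\le5),\qquad \|b\|_{H^{-1}}\le C/K .
\end{equation}
For the last bound, apply Lemma \ref{lem:trace} of the appendix to a test function $v$ on each of the horocycle arcs $\{r={\rm const}\}$, $|r|\le\ell/K$. This gives $|\langle b,v\rangle|\le CK^{-1}\|v\|_{H^1}$.

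Put $\nu_k=(\lambda_k-\frac14)^{1/2}$ for $\lambda_k\ge1$, and
$$w_t=\sum_{1\le\lambda_k\le K^4}\langle b,\varphi_k\rangle\frac{\sin(\nu_kt)}{\nu_k}\,\varphi_k .$$
This solves the equation and has bounded coefficients. Since $w_0=0$, the function $\Phi_0=\dot w_0$ is the spectral projection of $b$ to the range $[1,K^4]$. The finitely many terms of $b$ with $\lambda_k<1$ are uniformly $O(1/K)$, by \eqref{eq:b}. The part of $b$ with $\lambda_k>K^4$ has $H^2$ norm at most $K^{-6}\|b\|_{H^5}\le CK^{-3/2}$. By the Sobolev embedding it is also uniformly $O(1/K)$. This proves \eqref{eq:init}.

For $\lambda_k\ge1$ the numbers $\nu_k$ and $(1+\lambda_k)^{1/2}$ are comparable. So \eqref{eq:b} gives, for all $t$,
$$
\|w_t\|_{L^2}\le CK^{-1},\quad
\|w_t\|_{H^1}+\|\dot w_t\|_{L^2}\le CK^{-1/2},\quad
\|w_t\|_{H^2}+\|\dot w_t\|_{H^1}\le CK^{1/2}.
$$
Apply Lemma \ref{lem:trace} to $w_t$, to $\dot w_t$, and to the Lipschitz function $|\nabla w_t|$, whose gradient is bounded by $|\nabla^2w_t|$. Since $|Xw_t|\le|\nabla w_t|$, this yields \eqref{eq:arc}.
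\end{proof}

The function required in $P3$ will be
$$f=e^{-R/2}\Phi_R .$$
It belongs to the span of the $\varphi_k$ and $X\varphi_k$ with $1\le\lambda_k\le K^4$, hence to a space $E_i$ that depends only on $K$. Its coefficients are $O(T^{-1/2})$, so $\|f\|\le C(K)T^{-1/2}$. Define
$$Z_r(\xi)=e^{r/2}\Phi_r(g_rh_\xi y),\qquad G(v)=\int_0^vZ_R(\xi)\,d\xi .$$
Since $h_{e^R\xi}x=g_Rh_\xi y$, a change of variables gives
\begin{equation}\label{eq:IG}
I_f(x,u)=G(\ell u/T).
\end{equation}

\subsection{Transport along the geodesic flow}

\begin{lemma}\label{lem:transport}
Let $\vartheta$ be a smooth function supported in an interval $U$. Let $0\le r_0\le R$ satisfy $e^{r_0}|U|\ge1$. Then
$$
\Big|\int\vartheta\,(Z_R-Z_{r_0})\,d\xi\Big|\le CK^{-3/4}e^{-3r_0/2}\,|U|\,\sup|\vartheta''| .
$$
\end{lemma}

\begin{proof}
Let $W(t,\xi,r)=e^{r/2}w_t(\Psi_y(\xi,r))$. By \eqref{eq:lap},
$$
\partial_t^2W-\partial_r^2W=e^{-2r}\partial_\xi^2W,\qquad
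(\partial_t-\partial_r)W=e^{r/2}\Phi_t(g_rh_\xi y).
$$
Thus $Z_r(\xi)$ is the value of $(\partial_t-\partial_r)W$ at $(r,\xi,r)$, and its derivative in $r$ is the value of $(\partial_t+\partial_r)(\partial_t-\partial_r)W$ at the same point. Integrating by parts twice in $\xi$, we get
$$
\frac d{dr}\int\vartheta Z_r\,d\xi=e^{-3r/2}\int\vartheta''(\xi)\,w_r(h_{e^r\xi}g_ry)\,d\xi .
$$
For $r\ge r_0$ and $\xi\in U$, the points $h_{e^r\xi}g_ry$ describe a horocycle arc of length at least $1$. By \eqref{eq:arc}, the mean of $|w_r|$ on such an arc is at most $CK^{-3/4}$. Integration over $r\in[r_0,R]$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:bump}
Let $0<d\le1$. Let $\vartheta$ be smooth and supported in an interval $U$ of length $2d$, with $|\vartheta|\le1$ and $|\vartheta''|\le d^{-2}$. Then $|\int\vartheta Z_R\,d\xi|\le Cd^{1/2}$.
\end{lemma}

\begin{proof}
Put $r_0=\min(R,\ln(1/d))$. The integral $\int_UZ_{r_0}^2\,d\xi$ equals the integral of $\Phi_{r_0}^2$ over a horocycle arc of length $2de^{r_0}\le2$. It is therefore bounded, by \eqref{eq:arc}. The Cauchy--Schwarz inequality gives $|\int\vartheta Z_{r_0}\,d\xi|\le Cd^{1/2}$.

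If $r_0=R$ we are done. Otherwise $e^{-r_0}=d$, and Lemma \ref{lem:transport} bounds $|\int\vartheta(Z_R-Z_{r_0})\,d\xi|$ by $Cd^{3/2}\cdot d\cdot d^{-2}=Cd^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

Fix a nonnegative $\kappa\in C_c^\infty((-1,1))$ with integral one. For $0<d\le1$ let $\kappa_d=d^{-1}\kappa(\cdot/d)$ and $G_d=G*\kappa_d$. Then $G_d'=Z_R*\kappa_d$. Moreover $G_d-G_{d/2}=Z_R*\vartheta_*(\cdot/d)$, where $\vartheta_*\in C_c^\infty((-1,1))$ is the compactly supported primitive of $\kappa_1-\kappa_{1/2}$. Lemma \ref{lem:bump} gives
$$|G_d'|\le Cd^{-1/2},\qquad|G_d-G_{d/2}|\le Cd^{1/2}.$$
Since $G$ is continuous, summing the second inequality over $d,d/2,d/4,\dots$ yields
\begin{equation}\label{eq:Gd}
\sup|G-G_d|\le Cd^{1/2}.
\end{equation}

For $0<|v|\le\ell$ take $d=|v|$. As $G(0)=0$, we obtain
$$|G(v)|\le2\sup|G-G_d|+|v|\sup|G_d'|\le C|v|^{1/2}.$$
By \eqref{eq:IG}, this is the second inequality of $P3$. Its constant does not depend on $K$.

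Now let $d\le\ell$ and $|v|\le\ell$. Apply Lemma \ref{lem:transport} with $r_0=0$, $U=[v-1,v+1]$ and $\vartheta=\kappa_d(v-\cdot)$. Together with \eqref{eq:init} this gives
$$
G_d'(v)=(Z_0*\kappa_d)(v)+O(K^{-3/4}d^{-3})=q(v)+O(d+K^{-3/4}d^{-3}).
$$
We integrate from $0$ to $v$, and use \eqref{eq:Gd} and the identity $\int_0^vq=\psi(v/\ell)$. The result is
$$|G(v)-\psi(v/\ell)|\le C\big(d^{1/2}+K^{-3/4}d^{-3}\big)\qquad(|v|\le\ell).$$
Given $\eta>0$, choose first $d$ and then $K$ so that the right hand side is at most $\eta$. These choices do not depend on $x$, $T$ or $\psi$. By \eqref{eq:IG}, this is the first inequality of $P3$. Theorem \ref{thm:C} is proved. \hfill$\Box$

\section{The analytic case}\label{sec:an}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $\bar\tau=1$. For a small $c_0>0$, let $\zeta_{2k-1}$ and $\zeta_{2k}$ be independent and uniformly distributed on the interval
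$$[-c_02^{-k}e^{-\lambda_k},\ c_02^{-k}e^{-\lambda_k}].$$
Then $\Xi=v_1+Xv_2$, where $v_1=\sum_k\zeta_{2k-1}\varphi_k$ and $v_2=\sum_k\zeta_{2k}\varphi_k$. Both series converge in $C^\infty(S)$. If $c_0$ is small, then $\tau=1+\Xi$ is positive for every value of the coefficients.

Since $\lambda^ne^{-\lambda}\le n!$, we have $\|\Delta^nv_i\|_{L^2}\le c_0\,n!$ for all $n\ge0$. By the theorem of Kotake and Narasimhan \cite{KN}, a function with $\|\Delta^nv\|_{L^2}\le C^{n+1}(2n)!$ for all $n$ is real analytic. Hence $\tau$ is real analytic, and so are the flow $(h^\tau_t)$ and its invariant volume $\mu_\tau$.

By Marcus's theorem \cite{Mrc}, every smooth time change of the horocycle flow of a closed hyperbolic surface is mixing. So the diffeomorphism $\cT=h^\tau_1$ is mixing. By Theorem \ref{thm:B}(a), it is almost surely equidistributed along $(P(n))$ and $(P(p_n))$ for all nonconstant $P\in\mathbb Z[t]$.
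\end{proof}

These flows even have countable Lebesgue spectrum, by \cite{FU,FFK}. Letting $c_0\to0$ shows that they can be taken arbitrarily close to the horocycle flow in the $C^\infty$ topology.

\appendix
\section{A trace estimate}

The following standard inequality was used in Section \ref{sec:horo}.

\begin{lemma}\label{lem:trace}
There is $C=C(S)$ such that for every Lipschitz function $v$ on $S$ and every $y\in M$
$$
\int_0^1v(\pi h_sy)^2\,ds\le C\|v\|_{L^2}\big(\|v\|_{L^2}+\|\nabla v\|_{L^2}\big).
$$
\end{lemma}

\begin{proof}
Let $V=v\circ\Psi_y$. For each $\xi$,
$$
V(\xi,0)^2=-\int_0^1\partial_r\big((1-r)V^2\big)\,dr\le\int_0^1\big(V^2+2|V||\partial_rV|\big)\,dr .
$$
Integrate over $\xi\in[0,1]$. The square $[0,1]^2$ lies in a hyperbolic ball of fixed radius, so $\Psi_y$ has bounded multiplicity on it, uniformly in $y$. Also $d\xi\,dr\le e^rd\xi\,dr$ there, and the latter is the area form. The Cauchy--Schwarz inequality concludes the proof.
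\end{proof}

\end{document}
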